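\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

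\begin{document}

\title[Hamiltonian cycles in subhypergraphs of random hypergraphs]
{On Hamiltonian cycles in dense subhypergraphs of sparse random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 05C65. Secondary: 05C45, 05C80}
\keywords{Hamiltonian cycles, Dirac's theorem, random hypergraphs, resilience}

\begin{abstract}
We prove that for all $k\ge 3$ and $\alpha>0$ there is a constant $C$ such that for $p\ge C\log n/n$ asymptotically almost surely every spanning subhypergraph of the random hypergraph $G^{(k)}(n,p)$ with minimum $(k-1)$-degree at least $(1/2+\alpha)pn$ has a tight Hamiltonian cycle. The constant $1/2$ and the order of magnitude of $p$ are optimal. Allen, Parczyk, and Pfenninger had obtained this conclusion for $p\ge n^{-1+\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

By Dirac's theorem~\cite{Dirac}, a complete graph remains Hamiltonian when an adversary deletes less than half of the edges at each vertex. Lee and Sudakov~\cite{LeeS} showed that random graphs behave in essentially the same way once their degrees exceed a large multiple of $\log n$. We prove the corresponding theorem for hypergraphs of every uniformity.

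\subsection{Hamiltonian cycles and random hypergraphs}
A $k$-uniform hypergraph $H$ has a (tight) \emph{Hamiltonian cycle} if its vertices can be arranged cyclically so that any $k$ consecutive ones form an edge. We write $\delta_i(H)$ for the least number of edges containing a set of $i$ vertices. The following extension of Dirac's theorem, which confirms a conjecture of Katona and Kierstead~\cite{KK} asymptotically, is due to R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS}.

\begin{theorem}\label{t:RRS}
Let $k\ge 3$ and $\alpha>0$. For large $n$, every $k$-uniform hypergraph $H$ on $n$ vertices with $\delta_{k-1}(H)\ge(\frac12+\alpha)n$ has a Hamiltonian cycle.
\end{theorem}

The optimal condition on $\delta_{k-2}$ was found by Polcyn, Reiher, R\"odl, and Sch\"ulke~\cite{PRRS} and by Lang and Sanhueza-Matamala~\cite{LS}. For later progress see~\cite{LSV,LWZZ}.

One would like to know whether such theorems survive when the complete hypergraph is replaced by the random hypergraph $G^{(k)}(n,p)$, in which every $k$-set is an edge independently with probability $p$. For graphs this question of \emph{local resilience} was raised by Sudakov and Vu~\cite{SV}, answered in~\cite{LeeS}, and refined in~\cite{Mont,NST}. For hypergraphs there are results on perfect matchings~\cite{FH}, Berge cycles~\cite{CEP}, and loose cycles~\cite{AKLMS,PT}. The strongest result on tight cycles known to us is due to Allen, Parczyk, and Pfenninger~\cite{APP}, who transferred Theorem~\ref{t:RRS} to $G^{(k)}(n,p)$ for $p\ge n^{-1+\alpha}$. We reach the optimal range.

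\begin{theorem}\label{t:main}
For every $k\ge3$ and $\alpha>0$ there is a constant $C$ such that for $p\ge C\log n/n$ the following holds asymptotically almost surely. Every spanning subhypergraph $H$ of $G^{(k)}(n,p)$ with $\delta_{k-1}(H)\ge(\frac12+\alpha)pn$ has a Hamiltonian cycle.
\end{theorem}

Intersecting $G^{(k)}(n,p)$ with the examples in~\cite{KK} shows that $\frac12$ cannot be lowered. The range of $p$ is optimal up to the value of $C$: for $p\le\log n/n$ some $(k-1)$-set is typically in no edge, and the statement becomes void. Theorem~\ref{t:main} implies the theorem of Ferber and Hirschfeld~\cite{FH} on perfect matchings. It should not be confused with the results in~\cite{JLS,KMP} on random subhypergraphs of a fixed dense hypergraph, where the adversary moves before the random edges are known.

Conditions on $\delta_i$ with $i\le k-2$ do not transfer in this form. Indeed, fix a vertex $v$ and delete every edge that avoids $v$ and shares $k-1$ vertices with an edge through $v$. This destroys all Hamiltonian cycles, but for $C\log n/n\le p=o(1)$ it changes each $i$-degree only by a factor of $1-o(1)$.

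Two problems remain open. Hamiltonian cycles appear in $G^{(k)}(n,p)$ already when $p$ has order $1/n$ (see~\cite{DF}). Does Theorem~\ref{t:main} extend to $p\ge C/n$ if every $(k-1)$-set is required to keep a $(\frac12+\alpha)$-proportion of its own edges? Moreover, our proof yields no efficient algorithm. Even without an adversary, the algorithm of~\cite{AKPP} needs $p\ge C\log^3n/n$.

\subsection{Organisation and Overview}
After the preliminaries in Section~\ref{s:pre} we prove a Connecting Lemma in Section~\ref{s:con}. As in~\cite{PRRS}, connectivity is derived from properties of the $2$-uniform links. In Section~\ref{s:abs} we build absorbers.

At this point the usual absorption strategy runs into a gap. Our absorbers have $\log^{2-o(1)}n$ vertices, so they can take care of at most $n/\log^{2-o(1)}n$ vertices. A path built vertex by vertex, however, tends to get stuck while about $n/\log n$ vertices are uncovered. We therefore cover the vertices by a non-constructive argument, inserting many short paths into a fixed cycle. Section~\ref{s:cov} shows that this can be done fractionally.

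The main idea is to treat a counterexample $H$ as a random object and to reveal only a sample of its short paths. The sample carries much less information than the random hypergraph. Hence, conditionally on the sample, the fractional covering averages out to a \emph{dense} one, which can be rounded (Section~\ref{s:round}). On the other hand, further samples are then almost independent. In Section~\ref{s:sam} we deduce, using the method of Park and Pham~\cite{PP}, that every covering in the dense model must contain one of a few `conflicts'. In Section~\ref{s:main} we construct a covering without conflicts and thus reach a contradiction.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}
We fix $k\ge3$ and constants $\alpha,k^{-1}\gg\beta\gg\gamma\gg C^{-1}$, and we set
\[
\xi=10^{-3},\quad \eps=10^{-5},\quad V=[n],\quad d=C\log n,\quad p=\frac dn,\quad \Lambda=\frac{\log n}{\log\log n}\,.
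\]
Throughout, $n$ is large and implied constants depend only on the fixed constants. We often use $e^{O(\Lambda)}=n^{o(1)}$ and $\Lambda=o(d)$. Irrelevant roundings are ignored. For the inequalities of Chernoff, Azuma, and Janson we refer to~\cite{JLR}.

A \emph{tuple} is a sequence of $k-1$ distinct vertices. A \emph{neighbour} of a tuple or $(k-1)$-set is a vertex completing it to an edge. If $y$ is a neighbour of $(x_1,\dots,x_{k-1})$, then a \emph{forward step} leads from this tuple to $(x_2,\dots,x_{k-1},y)$ and a \emph{backward step} leads to $(y,x_1,\dots,x_{k-2})$. Both steps \emph{use} the edge $x_1\dots x_{k-1}y$. A \emph{walk} is a sequence of steps, and its \emph{pattern} is the sequence of their directions. A \emph{block} consists of $k-1$ steps in the same direction. A walk \emph{backtracks} at a tuple if it enters and leaves the tuple using the same edge. It is \emph{injective} if the vertices of its first tuple and the added vertices are all distinct. A \emph{path} is an injective walk of forward steps; we identify it with its vertex sequence.

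Let $w$ be a nonnegative weight function on $k$-sets, and put $w(\bx)=\sum_yw(\bx y)$ for tuples~$\bx$. The \emph{$w$-walk} with a given pattern starts at $\bx$ with probability proportional to $w(\bx)$. From a tuple $\bx$ it adds $y$ with probability $w(\bx y)/w(\bx)$. This Markov chain is stationary, and its reversal is again a $w$-walk.

We need the following form of a theorem of Haxell~\cite{Hax}.

\begin{lemma}\label{l:hax}
Let $(\cF_i)_{i\in E}$ be finitely many finite families of sets of size at most $s$. Suppose that for every nonempty $E'\subseteq E$ and every set $Y$ with $|Y|\le2s|E'|$ some member of $\bigcup_{i\in E'}\cF_i$ is disjoint from $Y$. Then there are pairwise disjoint sets $F_i\in\cF_i$, $i\in E$. \qed
\end{lemma}

\subsection{Typical hypergraphs}
For a $k$-uniform hypergraph $G$ on $V$ and a $(k-2)$-set $M$ let $A_M$ be the $n\times n$ adjacency matrix of the link graph $\{xy\colon Mxy\in G\}$. Let $J$ be the all-ones matrix.

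\begin{lemma}\label{l:typ}
There is a constant $K=K(k,\gamma)$ such that $G=G^{(k)}(n,p)$ is asymptotically almost surely \emph{typical} in the following sense.
\begin{enumerate}[label=\upshape(G\arabic*)]
\item\label{G1} Every $(k-1)$-set has at most $2d$ neighbours.
\item\label{G2} For every $(k-2)$-set $M$ we have $\|A_M-pJ\|\le d^{3/5}$.
\item\label{G3} For every $X\subseteq V$ at most $K|X|/d$ sets of size $k-1$ have more than $p|X|+\gamma d/k$ neighbours in $X$.
\item\label{G4} For every pattern of length $j\le\log n/\sqrt{\log\log n}$, at most $n^{k-3/2}d^j$ walks with this pattern neither backtrack nor are injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Chernoff's inequality gives~\ref{G1}. For each fixed $r$, the adjacency matrix of a binomial random graph of expected degree at most $d$ is within $O_r(\sqrt d)$ of its expectation in operator norm with probability at least $1-n^{-r}$ (see~\cite[Theorem~5.2]{LR}). This gives~\ref{G2}.

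For~\ref{G3} fix a set $X$ of size $x\ge1$ and $r=\lfloor Kx/d\rfloor+1$ sets of size $k-1$. Their total number of neighbours in $X$ is a sum of independent variables bounded by $k$, with mean at most $rpx$. It exceeds $rpx+r\gamma d/k$ with probability at most
\[
\exp\Bigl(-\frac{r\gamma d}{2k^2}\log\Bigl(1+\frac{\gamma n}{kx}\Bigr)\Bigr)\le\exp\bigl(-crd\log(en/x)\bigr)\,,
\]
where $c=c(k,\gamma)>0$. There are at most $(en/x)^xn^{kr}$ choices of the sets, so for $K=4/c$ and $C\ge4k/c$ the union bound applies.

For~\ref{G4} consider walks without backtracking whose first repeated vertex is added in their last step, say step $i$. Their $i$ edges are distinct. Indeed, the last edge contains the vertex added in step $i-1$, which lies in no edge used before that step. Hence the expected number of these walks is at most $(i+k)n^{k-2}d^i$. As there are $n^{o(1)}$ patterns, Markov's inequality bounds all these numbers by $n^{k-5/3}d^i$. By~\ref{G1} each such walk has at most $(2d)^{j-i}$ continuations.
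\end{proof}

For the rest of this section $G$ is typical. Set $L_0=\lceil3k\Lambda\rceil$.

\begin{lemma}\label{l:count}
If a pattern of length $j=O(\Lambda)$ begins with $L_0$ blocks, then between any two tuples there are at most $n^{o(1)}d^j/n^{k-1}$ walks in $G$ with this pattern.
\end{lemma}

\begin{proof}
By~\ref{G1} it suffices to treat patterns of exactly $L=L_0$ blocks. Let $B$ be the matrix indexed by $V^{k-1}$ with entry $A_M(x,y)/d$ in position $(xM,My)$ and zeros elsewhere. Here we put $A_M=pJ$ if $M$ has a repeated vertex. Then $dB$ bounds the number of forward steps, and its transpose does so for backward steps. Replacing every $A_M$ by $pJ$ yields a matrix of norm $1$ whose $(k-1)$-st power is the matrix $\Pi$ with all entries $n^{1-k}$. So by~\ref{G2} the matrix of the $i$-th block is $B_i=\Pi+E_i$ with $\|E_i\|\le d^{-1/3}$. By~\ref{G1} the absolute row and column sums of $B_i$ and $E_i$ are at most $2^k$. Thus every entry of
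\[
B_1\cdots B_L=E_1\cdots E_L+\sum_{i=1}^LE_1\cdots E_{i-1}\Pi B_{i+1}\cdots B_L
\]
is at most $d^{-L/3}+L2^{kL}n^{1-k}=n^{1-k+o(1)}$.
\end{proof}

\subsection{Blocked sets}
Let $X\subseteq V$ with $|X|\le\gamma n$. Start with the family of $(k-1)$-sets having more than $2\gamma d$ neighbours in $X$. As long as some further $(k-1)$-set lies in more than $\gamma d$ edges of $G$ containing a member of the family, add it. The members of the final family are \emph{$X$-blocked}. All other $(k-1)$-sets, and their orderings, are \emph{$X$-free}. By definition,
\begin{equation}\label{e:free}
\parbox{0.82\textwidth}{from an $X$-free tuple, all but at most $3\gamma d$ steps in a given direction add a vertex outside $X$ and lead to an $X$-free tuple.}
\end{equation}

\begin{lemma}\label{l:block}
At most $2K|X|/d$ sets are $X$-blocked.
\end{lemma}

\begin{proof}
By~\ref{G3} the initial family has size $z\le K|X|/d$, and we may assume $z>0$. Suppose that the process reaches a family $\cZ$ of size $2z$. For $(k-2)$-sets $M$ let $X_M=\{v\colon Mv\in\cZ\}$. Then $\sum_M|X_M|\le2kz$ and $p|X_M|=O(1)$. Each added set has more than $\gamma d/(k-1)$ neighbours in some $X_M$. By~\ref{G3} at most $2kKz/d<z$ sets were added, which is absurd.
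\end{proof}

\section{The Connecting Lemma}\label{s:con}

Sections~\ref{s:con}--\ref{s:cov} take place in the following situation.

\begin{setup}\label{setup}
The hypergraph $G$ is typical, $H\subseteq G$, and $V=V_1\cup\dots\cup V_5$ is a partition with $|V_1|=\dots=|V_4|=\beta n$. For every $i\in[5]$, every $(k-1)$-set has at least $(\frac12+3\alpha)p|V_i|$ neighbours in $V_i$ with respect to $H$. We write $V_0=V\setminus V_5$.
\end{setup}

Call $W\subseteq V$ \emph{ample} if $|W|\ge\beta n/2$ and every $(k-1)$-subset of $V$ has at least $(\frac12+2\alpha)p|W|$ neighbours in $W$ with respect to $H$. Each of $V_1,\dots,V_5$ is ample, and remains so after deleting $O(\Lambda)$ vertices.

\begin{prop}[Connecting Lemma]\label{p:con}
There is an integer $L_1$ with $2L_0<L_1=O(\Lambda)$ and the following property. Let $W$ be ample, let $|X|,|Y|\le\gamma n$, and let $\ba,\bb$ be disjoint tuples that are $X$-free and $Y$-free. For every pattern of $L$ blocks, where $L_1\le L=O(\Lambda)$, there are at least
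\[
n^{-o(1)}d^{(k-1)L}/n^{k-1}
\]
injective walks from $\ba$ to $\bb$ in $H$ with this pattern, all of whose tuples are $X$-free and all of whose vertices outside $\ba,\bb$ lie in $W\setminus(X\cup Y)$.
\end{prop}

The constant $\frac12$ enters through the following mixing statement.

\begin{lemma}\label{l:mix}
Let $W'\subseteq V$ with $|W'|\ge\beta n/10$. Let $\cZ$ be a family of $(k-1)$-sets such that every $(k-1)$-subset of $W'$ outside $\cZ$ has at least $(\frac12+\alpha)p|W'|$ neighbours in $H[W']$. Give each $k$-subset $e$ of $W'$ the weight
\[
w(e)=\mathbf 1[e\in H]+p\cdot\mathbf 1[e\text{ contains a member of }\cZ]\,,
\]
and let $\pi$ be the stationary distribution of the $w$-walk. Then on the functions of mean zero in $L^2(\pi)$ the transition operator of a block has norm at most $1-c$, for a constant $c>0$.
\end{lemma}

\begin{proof}
All tuples in $W'$ have weight $\Theta(d)$, so $\pi$ is within constant factors of the uniform distribution. Let $P$ be the operator of a forward step. A backward step gives its adjoint, so it suffices to consider $P^{k-1}$. Let $Q$ be the operator of a forward step in the complete hypergraph on $W'$. We first show that every function $f$ satisfies
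\begin{equation}\label{e:PQ}
\|Pf-Qf\|^2=O\bigl(\|f\|^2-\|Pf\|^2\bigr)\,.
\end{equation}
Fix a sequence $M$ of $k-2$ distinct vertices of $W'$, and let $x,y$ range over $W'\setminus M$. Let $f_0(M)$ be a median of the numbers $f(My)$ and put $g(y)=f(My)-f_0(M)$. Write $\bar g(x)$ and $s(x)$ for the mean and the variance of $g(y)$ when $y$ is added to $xM$ by the $w$-walk.

By~\ref{G2} there is a set $B$ of $o(n)$ vertices such that for $x\notin B$ the tuple $xM$ has at most $(\frac12+\frac\alpha2)p|W'|$ neighbours in each of $\{g>0\}$ and $\{g<0\}$. For such $x$, both $\{g\le0\}$ and $\{g\ge0\}$ are entered with probability $\Omega(1)$, whether or not $xM\in\cZ$. Hence $\bar g(x)^2=O(s(x))$. Moreover,~\ref{G2} yields
\[
\sum_{x\in B}\bar g(x)^2=O(d^{-2})\sum_{x\in B}\bigl((A_M+pJ)|g|\bigr)(x)^2=o\Bigl(\sum_yg(y)^2\Bigr)\,.
\]
Since $\sum_yw(My)g(y)^2=\sum_xw(xM)\bigl(s(x)+\bar g(x)^2\bigr)$, we obtain $\sum_yg(y)^2=O(\sum_xs(x))$. Summing over $M$, we see that the mean square of $f(My)-f_0(M)$ is $O(\|f\|^2-\|Pf\|^2)$. By convexity the same holds for $Pf(xM)-f_0(M)$ and $Qf(xM)-f_0(M)$. This proves~\eqref{e:PQ}.

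Now let $f$ have mean zero. Applying~\eqref{e:PQ} to $f,Pf,\dots,P^{k-2}f$ and telescoping gives $\|P^{k-1}f-Q^{k-1}f\|^2=O(\|f\|^2-\|P^{k-1}f\|^2)$. The function $Q^{k-1}f$ is within $o(\|f\|)$ of a constant, since each of its values is the average of $f$ over all but an $O(1/n)$-proportion of the tuples. Therefore $\|P^{k-1}f\|^2=O(\|f\|^2-\|P^{k-1}f\|^2)+o(\|f\|^2)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:con}]
Split $W\setminus(\ba\cup\bb)$ randomly into equal parts $W_1,W_2,W_3$. We may assume that every $(k-1)$-set has at least $(\frac12+\frac32\alpha)p|W_i|$ neighbours in each $W_i$. Put $W'=W_3\setminus(X\cup Y)$.

Starting at $\ba$, follow the first $L_0$ blocks of the pattern with vertices from $W_1$ and the next block with vertices from $W_3$. Let $j$ be the number of these steps. By~\eqref{e:free} each step has at least $\beta d/20$ choices that keep the walk injective, avoid $X\cup Y$, and lead to a tuple that is free for both sets. By Lemma~\ref{l:count} and its proof, there is a set $\cA$ of $e^{-O(\Lambda)}n^{k-1}$ tuples in $W'$ each of which is reached in at least $e^{-O(\Lambda)}d^j/n^{k-1}$ ways. Starting from $\bb$ and using $W_2$ in place of $W_1$ we get a similar set $\cA'$. The implied constants do not depend on $L$.

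Let $\cZ$ be the family of $X$-blocked or $Y$-blocked sets, so that $|\cZ|=O(n/d)$. Consider the $w$-walk from Lemma~\ref{l:mix} along the remaining $L'=L-2L_0-2$ blocks. Two events separated by $b$ complete blocks have covariance at most $(1-c)^b$ in absolute value. Choose $L_1=O(\Lambda)$ so large that
\[
(1-c)^{L'/2-2}\le\pi(\cA)\pi(\cA')/d\,.
\]
Then the walk leads from $\cA$ to $\cA'$ with probability $(1+o(1))\pi(\cA)\pi(\cA')$.

Given the past, it backtracks at a given time with probability $O(1/d)$. So for a time in the first half, the probability that it starts in $\cA$, backtracks at that time, and ends in $\cA'$ is $O(\pi(\cA)\pi(\cA')/d)$. By reversal the same holds in the second half. Since $\Lambda=o(d)$, the walk leads from $\cA$ to $\cA'$ without backtracking with probability $n^{-o(1)}$.

With probability $O(\Lambda/n)$ it uses a $k$-set containing a member of $\cZ$. Each single walk has probability at most $n^{1-k+o(1)}d^{-(k-1)L'}$, so the walks counted in~\ref{G4} have total probability at most $n^{-1/2+o(1)}$. Hence there are at least $n^{k-1-o(1)}d^{(k-1)L'}$ injective walks in $H[W']$ from $\cA$ to $\cA'$ that avoid $\cZ$. Attaching the initial and final parts gives the required number of walks.
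\end{proof}

We now fix two lengths of order $\Lambda$. With $L_2=\lceil L_1/\gamma^2\rceil$ let
\[
t=(k-1)(L_1-1)\quad\text{and}\quad\lambda=(k-1)(2L_2-1)\,.
\]
A path of $L_1$ blocks has $t$ inner vertices, and $t\le\gamma^2\lambda$.

\begin{cor}\label{c:link}
Let $W$ be ample and $|X|\le\gamma n$. Consider at most $\gamma n/(2t)$ pairs of disjoint $X$-free tuples outside $W$, no $(k-1)$-set occurring in more than two pairs. Then the pairs can be joined in $H$ by paths whose sets of inner vertices are pairwise disjoint $t$-subsets of $W\setminus X$.
\end{cor}

\begin{proof}
Take $r\ge1$ of the pairs and a set $Y$ with $|Y|\le2tr$. By Lemma~\ref{l:block} at most $8Ktr/d<r$ pairs contain a $Y$-blocked tuple. So Proposition~\ref{p:con} verifies the hypothesis of Lemma~\ref{l:hax}.
\end{proof}

\section{Absorbers}\label{s:abs}

By Corollary~\ref{c:link} we can join disjoint tuples from $V_1$ cyclically through $V_2$. Taking a suitable even number of them, we obtain a cycle $\Gamma=\bc_1\bc_2\dots\bc_{2m}$ in $H[V_1\cup V_2]$ that consists of $2m$ tuples, where $2n/\lambda\le m\le3n/\lambda$. The place between $\bc_i$ and $\bc_{i+1}$ is called \emph{gap $i$}. If we insert disjoint paths from $\bc_i$ to $\bc_{i+1}$ with new inner vertices into any set of gaps, we get a cycle again. The gaps $i>m$ are reserved for absorbers.

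\begin{dfn}
An \emph{absorber} for a vertex $u\notin V(\Gamma)$ consists of a gap $i>m$, a set $Z\subseteq V_3\setminus\{u\}$ with $|Z|\le\log^2n$, and two paths in $H$ from $\bc_i$ to $\bc_{i+1}$ whose sets of inner vertices are $Z$ and $Z\cup\{u\}$. Absorbers are \emph{disjoint} if their gaps are distinct and their sets $Z$ are disjoint.
\end{dfn}

\begin{prop}[Absorbing Lemma]\label{p:abs}
Every $u\notin V(\Gamma)$ can be given a list of $\log^4n$ disjoint absorbers such that the following holds. If $E\subseteq V\setminus V(\Gamma)$ has size at most $n/\log^8n$ and at most half of each list is forbidden, then the vertices in $E$ have pairwise disjoint absorbers from their lists, none of them forbidden.
\end{prop}

The cycle $\Gamma$ together with these lists is called a \emph{frame}. There are at most $\exp(n^{1+o(1)})$ possible frames on $V$. The construction below adapts an absorber for directed graphs from~\cite{FNNPS}.

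\begin{proof}
We first find $g=n/\log^4n$ disjoint absorbers for a given vertex $u$. Suppose fewer have been found, and let $X$ be the union of their sets $Z$. Only $o(m)$ sets are $X$-blocked. So there is an unused gap $i>m$ with $\bc_i$ and $\bc_{i+1}$ both $X$-free. As $k\ge3$, there is also an $X$-free set consisting of $u$ and $k-2$ vertices of $V_3\setminus X$. By~\eqref{e:free} it extends within $V_3\setminus X$ to a path $\ba_1u\bb_1$, where $\ba_1$ and $\bb_1$ are $X$-free tuples.

Let $q\in\{L_1,L_1+1\}$ be odd. Apply Proposition~\ref{p:con} in $V_3\setminus\{u\}$ to the pattern of $2q-1$ blocks that go alternately forward and backward. We get disjoint $X$-free tuples $\ba_1,\bb_2,\ba_2,\dots,\bb_q,\ba_q,\bb_1$ outside $X$ such that $\ba_j\bb_{j+1}$ is a path for all $j$ (indices modulo $q$) and $\ba_j\bb_j$ is a path for $j\ge2$. By Corollary~\ref{c:link} we can join $\bc_i$ to $\ba_1$, each $\bb_j$ with $j<q$ to $\ba_{j+1}$, and $\bb_q$ to $\bc_{i+1}$, using further vertices of $V_3\setminus X$. Denoting these connections by arrows, the two paths
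\begin{gather*}
\bc_i\to\ba_1u\bb_1\to\ba_2\bb_2\to\dots\to\ba_q\bb_q\to\bc_{i+1}\,,\\
\bc_i\to\ba_1\bb_2\to\ba_3\bb_4\to\dots\to\ba_q\bb_1\to\ba_2\bb_3\to\dots\to\ba_{q-1}\bb_q\to\bc_{i+1}
\end{gather*}
form a new absorber with $O(\Lambda^2)$ vertices.

Now choose the list of each $u$ at random from its $g$ absorbers. Regard an absorber as a set of size at most $s=2\log^2n$, consisting of $Z$ and its gap. Let $E'$ be a nonempty set of at most $n/\log^8n$ vertices and let $|Y|\le2s|E'|$. Since $|Y|/g\le1/16$, the probability that $Y$ meets at least half of the list of every $u\in E'$ is at most $2^{-|E'|\log^4n}$. For each value of $|E'|$ there are $\exp(O(|E'|\log^3n))$ choices of $E'$ and $Y$. So the lists can be chosen such that this never happens, and Lemma~\ref{l:hax} completes the proof.
\end{proof}

\section{Fractional covering}\label{s:cov}

\begin{dfn}
Let $\ba,\bb$ be disjoint tuples in $V_0$. A sequence $P\in V^\lambda$ is an \emph{$(\ba,\bb)$-core} if $\ba P\bb$ has no repeated vertex and no $k$ consecutive vertices in $V_0$. The core is \emph{real} if $\ba P\bb$ is a path in $H$. The \emph{pivot} of $P$ is its vertex in position $(k-1)(L_2-1)+1$. A probability distribution on the real $(\ba,\bb)$-cores is \emph{flat} if all its values are at most $n^\eps/D$, where
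\[
D=n^\lambda p^{\lambda+k-1}=d^{\lambda+k-1}/n^{k-1}\,.
\]
\end{dfn}

\begin{lemma}\label{l:base}
For all such $\ba,\bb$ and every $B\subseteq V\setminus(\ba\cup\bb)$ with $|B|\ge n/2$, there is a flat distribution under which the pivot is uniform on $B$ and all other vertices lie in $V_5$.
\end{lemma}

\begin{proof}
Choose a uniformly random vertex of $B$ and extend it randomly within $V_5$ to a tuple~$\bx$ starting with this vertex. Join $\ba$ to $\bx$ and then $\bx$ to $\bb$ by uniformly random paths of $L_2$ blocks through unused vertices of $V_5$. By Proposition~\ref{p:con} each outcome has probability at most $n^{o(1)}/D$.
\end{proof}

The \emph{load} of a vertex $v$ under distributions $\nu_1,\dots,\nu_s$ on sequences is $\sum_i\nu_i(\{P\colon v\in P\})$. Call $X\subseteq V$ \emph{thin} if $|X\setminus V_0|\le\beta n$ and no $(k-1)$-set has more than $\gamma d$ neighbours in $X\setminus V_0$ with respect to $G$.

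\begin{prop}[Covering Lemma]\label{p:cov}
Let $X$ be thin and let $\ba_1,\bb_1,\dots,\ba_s,\bb_s$ be pairwise disjoint tuples in $X\cap V_0$. Suppose that $\tau=\lambda s/|V\setminus X|$ lies in $[\frac12,1]$. Then there are flat distributions $\nu_i$ on the real $(\ba_i,\bb_i)$-cores avoiding $X$ under which every vertex has load at most $\tau+n^{-1/3}$.
\end{prop}

\begin{proof}
Put $V'=V\setminus X$. By the minimax theorem it suffices to find, for each probability vector $y$ on $V'$, flat distributions whose $y$-average load is at most $\tau+n^{-1/3}$. Let $V^-$ consist of the $\lceil|V'|/2\rceil$ vertices with the smallest values of $y$. The largest value $y^*$ on $V^-$ is at most $3/n$. Put $z=y-y^*$, and let $Z^+$ and $Z^-$ be the sums of $|z|$ over $V'\setminus V^-$ and $V^-$, respectively. Writing $z(P)$ for the sum of $z$ over $P$, we need random cores $P_i$ with
\begin{equation}\label{e:dual}
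\sum_i\EE z(P_i)\le\tau(Z^+-Z^-)+n^{-1/3}\,.
\end{equation}
Each $P_i$ will consist of a middle part of $\lambda-2t$ vertices and two connections.

Let $j^*$ be maximal with $2^{j^*}\le\gamma n$. For $0\le j\le j^*$ let $Y_j$ consist of the $2^j$ vertices with the largest values of $z$, and let $z_j\ge0$ be the least of these values. Then $2^{j^*}z_{j^*}\le Z^+$ and $\sum_j2^jz_j\le2Z^+$. Call a $(k-1)$-set \emph{bad} if it is $Y_j$-blocked for some $j$, or if it has fewer than $\alpha d$ neighbours in $V^-\setminus V_0$ with respect to $H$. The complement of $V^-\setminus V_0$ has size at most $(\frac12+7\beta)n$. So~\ref{G3} and Lemma~\ref{l:block} show that there are $O(n/d)$ bad sets.

\step{The middle part.}
Choose a uniformly random $(k-1)$-subset of $V^-$ that is not bad, and add a uniformly random $H$-neighbour from $V^-\setminus V_0$. Let $w(e)$ be the probability of obtaining the edge $e$, and run the $w$-walk forwards until it has $\lambda-2t$ vertices. Each starting tuple has probability $O(n^{1-k})$, and each step from a tuple that is not bad has probability $O(1/d)$.

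Every $v\in V^-$ lies in $\Omega(n)$ subsets of $V^-$ of size $k-1$, of which $o(n)$ are bad. Hence $v$ occupies any given position of the walk with probability
\[
\frac1k\sum_{e\ni v}w(e)\ge\frac{(1-o(1))(k-1)}{k|V^-|}\ge\frac{4/3-o(1)}{|V'|}\,.
\]
Conditionally on this event, the walk backtracks at a tuple that is not bad with probability $O(\Lambda/d)=o(1)$. Apart from such backtracking, the probability that the walk visits a bad set or fails to be injective is at most $n^{-2/5}$, by~\ref{G1} and~\ref{G4}.

Let the middle part be this walk conditioned on being injective and visiting no bad set. The condition has probability $1-o(1)$, and $-y^*\le z\le0$ on $V^-$. So the expected value of $z$ in each position is at most $-1.3Z^-/|V'|+n^{-2/5}y^*$. The $s$ middle parts therefore contribute at most $-\tau Z^-+n^{-1/3}$ to the left side of~\eqref{e:dual}.

\step{The connections.}
Let $j(i)$ be the largest $j$ such that $\ba_i$ and $\bb_i$ are $Y_j$-free. It exists, as no set is $Y_0$-blocked. Since $X$ is thin, $V_5\setminus X$ remains ample after deleting $O(\Lambda)$ vertices. Join $\ba_i$ to the middle part, and the middle part to $\bb_i$, by uniformly random paths of $L_1$ blocks through unused vertices of $V_5\setminus(X\cup Y_{j(i)})$. This yields a real core, and by Proposition~\ref{p:con} each outcome has probability at most $n^{o(1)}/D$.

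For $j<j^*$, Lemma~\ref{l:block} shows that $O(2^j/d)$ indices satisfy $j(i)=j$. Hence the connections contribute at most
\[
2t\Bigl(sz_{j^*}+\sum_jO(2^j/d)z_j\Bigr)\le\Bigl(\frac{4t}{\gamma\lambda}+o(1)\Bigr)Z^+\le\tau Z^+
\]
to the left side of~\eqref{e:dual}, as required.
\end{proof}

\section{Rounding}\label{s:round}

Let $\mu$ be a distribution on sequences of $\lambda$ distinct vertices. For an initial segment $Q$ of positive probability, possibly empty, let $\mu(v\mid Q)$ be the probability that $v$ comes next. We call $\mu$ \emph{smooth} if all these probabilities are at most $n^{-19/20}$. Distributions on real cores are far from smooth, but we will obtain smooth ones by averaging. They can be rounded by a variant of the online matching rule of Cohen and Wajc~\cite{CW}.

\begin{prop}[Rounding Lemma]\label{p:round}
Let $\mu_1,\dots,\mu_s$ be smooth distributions under which every vertex has load at most $1-n^{-1/20}$. Then there are random pairwise disjoint sequences $P_1,\dots,P_s$ such that for all $S\subseteq[s]$ and all sequences $Q_i$ we have
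\[
\PP(P_i=Q_i\text{ for all }i\in S)\le\prod_{i\in S}30^\lambda\mu_i(Q_i)\,.
\]
\end{prop}

\begin{proof}
Put $\delta=n^{-1/20}$ and $\zeta=n^{-1/4}$. We build $P_1,P_2,\dots$ vertex by vertex, in at most $n$ steps. We maintain numbers $u_v$, initially $1$, and write $Y_v=1/u_v$ if $v$ is unused and $Y_v=0$ otherwise. When the current sequence $P_i$ has the initial segment $Q$, put
\[
Z=\sum_v\mu_i(v\mid Q)Y_v\quad\text{and}\quad q_v=\mu_i(v\mid Q)Y_v/Z\,.
\]
Append $v$ with probability $q_v$, and decrease every $u_v$ by $\mu_i(v\mid Q)/Z$. For a previously unused vertex this multiplies $u_v$ by $1-q_v$. So each $Y_v$ is a martingale.

For $P$ in the support of $\mu_i$ let $g_{i,x}(P)=\frac{\delta n}\lambda\sum_Q\mu_i(x\mid Q)\in[0,1]$, where $Q$ runs over the proper initial segments of $P$. A \emph{test vector} is a vector of the form
\[
a(v)=\mu_i(v\mid Q)\,\EE_{\mu_i}[g\mid Qv]\,,\quad\text{where $g=1$ or $g=g_{i,x}$}\,.
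\]
Stop the process if some $u_v$ drops below $\delta/2$, or if $|\sum_va(v)(Y_v-1)|>\zeta$ for some test vector. Before stopping we have $|Z-1|\le\zeta$ and $q_v\le\frac12$, and each step changes $\sum_va(v)Y_v$ by at most $6/(\delta^2n)$. There are $\exp(O(\log^2n))$ test vectors. So by Azuma's inequality the second kind of stop has probability $o(1)$.

For a vertex $x$ let $F_x$ be the sum over $i$ of the $\mu_i$-expectation of $g_{i,x}$, given the part of $P_i$ built so far. Initially $F_x\le(1-\delta)\delta n/\lambda$. Each step changes $F_x$ by at most $1$, and the test vectors bound its expected change by $3\zeta$. By Azuma's inequality, with probability $1-o(1)$ no $F_x$ ever grows by more than $4\zeta n$. In this case
\[
1-u_x\le\frac{\lambda F_x}{(1-\zeta)\delta n}\le\frac{1-\delta+4\lambda\zeta/\delta}{1-\zeta}<1-\frac\delta2
\]
holds throughout. Hence the process finishes with probability $1-o(1)$.

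It remains to bound the probability of finishing with $P_i=Q_i$ for all $i\in S$. We may assume that the $Q_i$ are disjoint. Let $B$ be the set of their vertices whose steps are still to come. Put $\Phi=\prod_{v\in B}Y_v$ if the process has not stopped and has obeyed all prescriptions so far, and $\Phi=0$ otherwise. In expectation, a step without a prescription multiplies $\Phi$ by at most
\[
\Bigl(1-\sum_{v\in B}q_v\Bigr)\prod_{v\in B}(1-q_v)^{-1}\le1\,.
\]
A step prescribing $x$ after $Q$ multiplies it in expectation by at most
\[
\frac{\mu_i(x\mid Q)}Z\prod_v(1-q_v)^{-1}\le2e^2\mu_i(x\mid Q)\,.
\]
So the probability in question is at most $\prod_{i\in S}15^\lambda\mu_i(Q_i)$. Conditioning on the process finishing proves the proposition.
\end{proof}

\section{Sampling}\label{s:sam}

This section concerns arbitrary set systems. A \emph{cover} of a family $\cF$ is a family $\cG$ of nonempty sets such that every member of $\cF$ contains a member of $\cG$. Its \emph{$q$-cost} is $\sum_{T\in\cG}q^{|T|}$.

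\begin{prop}[Sampling Lemma]\label{p:sam}
Let $\Omega$ be a set with $\log|\Omega|\le\log^2n$, let $\cM$ be a family of subsets of $\Omega$ of size at most $n$, and let $0<\sigma\le n^{-2}$. Let $I$ be a random nonempty subset of $\Omega$ that never contains a member of $\cM$. Given $I$, choose $x_1,x_2,\ldots\in I$ independently and uniformly. Then there is an integer $j\le n^{2-\xi}$ such that the random set
\[
\cK=\{x\in\Omega\colon\PP(x_{j+1}=x\mid x_1,\dots,x_j)\ge\sigma\}
\]
has the following property with probability $1-o(1)$. The family $\{M\in\cM\colon M\subseteq\cK\}$ has a cover of $(n^{1+5\xi}\sigma)$-cost at most $n^{1/10}$.
\end{prop}

We need two facts about the random subset $\cK_q$ of a finite set $\cK$ that contains each element independently with probability $q$. The first is the fragmentation argument of Park and Pham~\cite{PP}, stopped early. The second is a variant of a result of Campos and Samotij~\cite{CS}. We include both proofs.

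\begin{lemma}\label{l:frag}
Let $\cF$ be a family of subsets of $\cK$, let $1\le r\le n$, and let $q>0$ be so small that the probabilities below are at most $1$.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{Fa} Suppose that all members of $\cF$ have size at most $n$, and let $W=\cK_{100q\log n}$. With probability at least $1-2^{1-r}$, there is a family of nonempty sets of $q$-cost at most $1$ with the following property. Every $F\in\cF$ contains one of these sets, or else a set $T$ with $|T|\le r$ such that $T\cup W$ contains a member of $\cF$.
\item\label{Fb} Suppose that all members of $\cF$ are nonempty and have size at most $r$, and that every cover of $\cF$ has $q$-cost at least $b$. Then $\cK_{r^2q}$ contains a member of $\cF$ with probability at least $1-e^{-b/12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{Fa} Consider a family of sets of size at most $L$, and let $W'=\cK_{64q}$. For each member $F$ choose a smallest set $T=F'\setminus W'$ among the members $F'\subseteq F\cup W'$, and call it the \emph{fragment} of $F$. Then $T\subseteq F$. By minimality, every member contained in $W'\cup T$ contains $T$. So each value of $W'\cup T$ arises from at most $2^L$ pairs $(W',T)$. Moreover, the probability of the outcome $W'$, multiplied by $(64q)^{|T|}$, is at most the probability of the outcome $W'\cup T$. Hence the expected $q$-cost of the fragments larger than $L/2$ is at most $2^L64^{-L/2}=4^{-L}$. With probability at least $1-2^{-L}$ their cost is at most $2^{-L}$.

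Set these fragments aside and repeat the argument with the remaining fragments, with $L/2$, and with a new independent set $W'$. Start with $\cF$ and $L=n$, and continue while $L>r$. The union of the sets $W'$ can be coupled to lie in $W$, and the fragments set aside form the required family.

\ref{Fb} Choose weights $w_F\ge0$ maximising $\mu=\sum_Fw_F$ subject to $\sum_{F\supseteq T}w_F\le(rq)^{|T|}$ for all nonempty $T$. The sets $T$ for which equality holds form a cover. Therefore
\[
b\le\sum_Fw_F\sum_{\emptyset\ne T\subseteq F}r^{-|T|}\le2\mu\,.
\]
Mark each $F$ independently with probability $w_F/(r^2q)^{|F|}$. The expected number of marked members inside $\cK_{r^2q}$ is $\mu$. The expected number of ordered pairs of distinct intersecting ones is at most $\sum_Fw_F\sum_{\emptyset\ne T\subseteq F}r^{-|T|}\le2\mu$. By Janson's inequality the probability that there is none is at most $e^{-\mu/6}$.
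\end{proof}

The first step of the next proof is the entropy argument known as pinning~\cite{Mon,RT}.

\begin{proof}[Proof of Proposition~\ref{p:sam}]
Put $q=n^{1+5\xi}\sigma$, $r=n^{12\xi}$, $s_1=n^{1+5\xi}\log^2n$, and $s_2=4n^{1+5\xi}r^2$. Let $h_j$ be the entropy of $x_{j+1}$ given $x_1,\dots,x_j$, and let $\bar\nu_j$ be the corresponding conditional distribution. By exchangeability, $\log|\Omega|\ge h_0\ge h_1\ge\dots\ge0$.

Let $\Delta_j(s)$ be the expected Kullback--Leibler divergence of the conditional distribution of $(x_{j+1},\dots,x_{j+s})$ from the product distribution $\bar\nu_j^{\otimes s}$. Then
\[
\Delta_j(s)=\sum_{0\le i<s}(h_j-h_{j+i})\le s(h_j-h_{j+s})\,,
\]
whence $\sum_j\Delta_j(s)\le s^2\log^2n$. So we can fix $j\le n^{2-\xi}$ with
\[
\Delta_j(s_1)\le n^{11\xi+o(1)}\quad\text{and}\quad\Delta_j(s_1+s_2)\le n^{59\xi+o(1)}\,.
\]
We use the following consequence of the data processing inequality. Suppose that an event depends on $x_1,\dots,x_{j+s}$ and has probability at most $e^{-a}$ under $\bar\nu_j^{\otimes s}$ for every value of $x_1,\dots,x_j$. Then its true probability is at most $(\Delta_j(s)+1)/a$.

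Let $W$ be the set of the $s_1$ samples after $x_j$, and let $W'$ be the set of the next $s_2$ samples. For $s\sigma\le1$, a set of $s$ independent samples from $\bar\nu_j$ can be coupled to contain $\cK_{s\sigma/4}$ except with probability $e^{-\Omega(s)}$. To see this, take a Poisson number of samples with mean $s/2$.

Let $\cF(W)$ be the family of sets $T\subseteq\cK$ with $|T|\le r$ such that $T\cup W$ contains a member of $\cM$. Consider the following two events.
\begin{enumerate}[label=\upshape(\arabic*)]
\item The members of $\cM$ inside $\cK$ that contain no member of $\cF(W)$ have no cover of $q$-cost at most $1$.
\item The family $\cF(W)$ has no cover of $q$-cost at most $n^{1/10}-1$, and $W\cup W'$ contains no member of $\cM$.
\end{enumerate}
By Lemma~\ref{l:frag}, under the product distribution these events have probability $e^{-\Omega(r)}$ and $e^{-\Omega(n^{1/10})}$, respectively. So their true probabilities are $o(1)$. In truth $W\cup W'\subseteq I$ never contains a member of $\cM$. Hence with probability $1-o(1)$ both covers exist, and their union is as required.
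\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:main}

It suffices to show that for $p=d/n$ asymptotically almost surely every spanning $H\subseteq G^{(k)}(n,p)$ with $\delta_{k-1}(H)\ge(\frac12+4\alpha)d$ is Hamiltonian. Indeed, suppose that $p'>p$ and that $G^{(k)}(n,p')$ has a non-Hamiltonian spanning subhypergraph of minimum $(k-1)$-degree at least $(\frac12+5\alpha)p'n$. Retaining each edge with probability $p/p'$ then produces a counterexample for $p$ with probability $1-o(1)$, by Chernoff's inequality. Since $\alpha$ is arbitrary, the theorem follows.

\subsection{A random counterexample}
Assume that for infinitely many $n$, with probability bounded away from zero, $G=G^{(k)}(n,p)$ is typical and has a non-Hamiltonian spanning subhypergraph $H=H(G)$ with $\delta_{k-1}(H)\ge(\frac12+4\alpha)d$. An independent random partition satisfies Setup~\ref{setup} with probability $1-o(1)$, and then $H$ has a frame.

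By averaging we can fix the partition, the hypergraph $G[V_0]$, and the frame so that the following holds. Let $\PP_0$ be the measure in which the $k$-sets not inside $V_0$ are edges independently with probability $p$. Then the event that $H$ exists, satisfies Setup~\ref{setup}, and has this frame has $\PP_0$-probability at least $\exp(-n^{1+o(1)})$. Let $\PP$ be $\PP_0$ conditioned on this event.

A pair of \emph{arms} for a gap $i\in[m]$ is a pair $a=(a^+,a^-)$ of disjoint sequences of $t$ vertices from $V_4$ such that $\bc_ia^+$ and $a^-\bc_{i+1}$ are paths in $G[V_0]$. A \emph{core for $a$} is a core between the last tuple of $a^+$ and the first tuple of $a^-$. A \emph{piece} is a triple $(i,a,P)$ consisting of a gap, a pair of arms for it, and a core for these arms. Its \emph{edges} are the sets of $k$ consecutive vertices in $\bc_ia^+Pa^-\bc_{i+1}$. The $\lambda+k-1$ edges involving a position of $P$ are its \emph{core edges}. They are distinct, and none of them lies inside $V_0$.

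The set $\Omega$ of all pieces is deterministic and has size at most $m(2d)^{2t}n^\lambda$. Let $\cM$ consist of all sets of at most $n$ pieces whose edges, together with those of the frame, contain a Hamiltonian cycle. Let $I$ be the set of pieces all of whose edges belong to $H$. It contains no member of $\cM$. It is nonempty by Lemma~\ref{l:base}, and Lemma~\ref{l:count} gives $|I|\le n^{o(1)}md^{2t}D$. Apply Proposition~\ref{p:sam} with
\[
\sigma=n^{-\xi-\lambda}d^{-2t}/m\,.
\]
We obtain $j$, a set $\cK$ and, with probability $1-o(1)$, a cover $\cG$. Both $\cK$ and $\cG$ are determined by $x_1,\dots,x_j$; if no cover exists, put $\cG=\emptyset$. Since $\PP(x_{j+1}\notin\cK)\le\sigma|\Omega|$, we have
\begin{equation}\label{e:out}
\EE|I\setminus\cK|\le n^{-\xi+o(1)}md^{2t}D\,.
\end{equation}

A \emph{system} $A$ assigns pairs of arms $A_i$ to some of the gaps $i\in[m]$, which we call \emph{filled}, such that all arms are pairwise disjoint and form paths in $H$ with their tuples from $\Gamma$. Given $G$, and independently of the samples, choose a system with probability proportional to $\theta^{|A|}$. Here $|A|$ is the number of filled gaps and $\theta=n^{\eps/2}d^{-2t}$. Writing $A_{-i}$ for the restriction to the other gaps, we have
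\begin{equation}\label{e:gibbs}
\PP(A_i=a\mid G,x_1,\dots,x_j,A_{-i})\le\theta\,.
\end{equation}
The \emph{data} consist of $x_1,\dots,x_j$ and $A$.

\subsection{The dense model}
For a filled gap $i$ put $\pi_i(P)=\PP((i,A_i,P)\in I\mid\text{data})$. Call $P$ \emph{allowed} at $i$ if $(i,A_i,P)\in\cK$. Let $\cB_i$ consist of the $\lceil n^{\lambda-\xi}\rceil$ sequences in $V^\lambda$ with the largest values of $\pi_i$, ties being broken by a fixed rule. The filled gap $i$ is \emph{good} if the sum of $\pi_i$ over the sequences that are in $\cB_i$ or not allowed is at most $n^{\eps-\xi}D$. In this case
\begin{equation}\label{e:top}
\pi_i(P)\le n^{\eps-\lambda}D\quad\text{for all }P\notin\cB_i\,.
\end{equation}
A \emph{conflict} is a member of $\cG$ consisting of pieces $(i,A_i,P)$ with distinct gaps and pairwise disjoint cores. Put $\omega=n^{3\xi-\lambda}$.

\begin{claim}\label{c:data}
With probability $1-o(1)$ all but $o(m)$ gaps in $[m]$ are good, and
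\begin{equation}\label{e:conf}
\sum_{T\text{ conflict}}(2\omega)^{|T|}\le n^{1/8}\,.
\end{equation}
\end{claim}

\begin{proof}
By~\eqref{e:gibbs}, a set $T\in\cG$ becomes a conflict with probability at most $\theta^{|T|}$. Since $2\omega\theta\le n^{1+5\xi}\sigma$, Markov's inequality gives~\eqref{e:conf}.

Let $X$ be the set of vertices of the arms in $A$. Then $|X|\le2tm\le\gamma n$, so only $O(tm/d)=o(m)$ gaps are adjacent to an $X$-blocked tuple. By~\eqref{e:free}, any other unfilled gap can be filled in at least $(\beta d/4)^{2t}$ ways. Hence a given gap is of the latter kind with probability at most $1/(\theta(\beta d/4)^{2t})=o(1)$. So the expected number of unfilled gaps is $o(m)$.

Next fix a gap $i$ and values of $x_1,\dots,x_j$ and $A_{-i}$. Let $\cB$ be the deterministic set of pieces $(i,a,P)$ such that $A_i=a$ is possible and would lead to $P\in\cB_i$. Call a piece \emph{present} if its core edges lie in $G$. Under $\PP_0$ the expected number of present pieces in $\cB$ is at most $\mu=2(2d)^{2t}n^{-\xi}D$.

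We use the deletion argument of R\"odl and Ruci\'nski~\cite{RR}. Let $s=n^{2-\xi}\log^3n$. The expected number of sequences of $s$ present pieces from $\cB$ with disjoint sets of core edges is at most $\mu^s$. So with $\PP_0$-probability at least $1-2^{-s}$ there are at most $(2\mu)^s$ such sequences. In this case some set of at most $s(\lambda+k)$ edges contains a core edge of all but at most $2\mu$ present pieces from $\cB$, for otherwise a greedy choice would give more sequences.

In a piece, every core edge is preceded and followed by at least $t$ steps. If $G$ is typical, two applications of Lemma~\ref{l:count} show that a given edge is a core edge of at most $n^{o(1)}d^{2t}D/n^{k-1}$ present pieces at gap $i$. As $k\ge3$, it follows that at most $n^{-\xi+o(1)}d^{2t}D$ pieces from $\cB$ are present.

There are $\exp(O(n^{2-\xi}\log^2n))$ choices of $i$, $x_1,\dots,x_j$, and $A_{-i}$. So even under $\PP$ this bound holds for all of them, except with probability $e^{-\Omega(s)}$. Together with~\eqref{e:out} and~\eqref{e:gibbs} it yields
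\[
\EE\sum_{i\text{ filled}}\bigl|\{P\colon(i,A_i,P)\in I,\text{ and $P\in\cB_i$ or $P$ is not allowed}\}\bigr|\le n^{\eps/2-\xi+o(1)}mD\,.
\]
Given the data, the $i$-th summand has as its expectation the sum in the definition of a good gap. Markov's inequality completes the proof.
\end{proof}

We now fix data for which the cover $\cG$ exists and Claim~\ref{c:data} holds. The hypergraphs $G$ and $H$ remain random, with their conditional distribution. The next claim turns distributions on real cores into smooth distributions on allowed cores.

\begin{claim}\label{c:smooth}
Let $i$ be good. Let $\nu$ be a function of $G$ which, with conditional probability at least $1-1/n$, is a flat distribution on the real cores for $A_i$, and which is zero otherwise. Let $\bar\nu$ be its conditional expectation. Then there is a smooth distribution $\mu$ on the cores allowed at $i$ such that
\[
\mu\le(1+n^{-\xi/2})\bar\nu\quad\text{and}\quad\mu\le2n^{2\eps-\lambda}\,.
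\]
\end{claim}

\begin{proof}
We have $\bar\nu\le n^\eps\pi_i/D$. Delete the sequences that are in $\cB_i$ or not allowed. This removes a mass of at most $n^{2\eps-\xi}$, and by~\eqref{e:top} all remaining values are at most $n^{2\eps-\lambda}$. Next, as long as an initial segment of some length $r\ge1$ has positive remaining mass below $n^{-\xi-r}$, delete all its extensions. This removes a mass of at most $\lambda n^{-\xi}$. After normalising, both inequalities hold and all conditional probabilities are at most $n^{2\eps+\xi-1}$.
\end{proof}

\subsection{A Hamiltonian cycle without conflicts}
It remains to find a member of $\cM$ that consists of pieces $(i,A_i,P)\in\cK$ with distinct gaps and disjoint cores, and that contains no conflict. This will contradict the fact that $\cG$ is a cover. From now on we abbreviate $(i,A_i,P)$ to $(i,P)$.

For a gap or a vertex $x$, let $\deg(x)$ be the sum of $\omega^{|T|}$ over all conflicts $T$ having a piece at the gap $x$ or with the vertex $x$ in its core. By~\eqref{e:conf},
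\begin{equation}\label{e:deg}
\sum_x\deg(x)\le(\lambda+1)n^{1/8}\,.
\end{equation}
Call $x$ \emph{heavy} if $\deg(x)>n^{-1/2}$. There are at most $n^{2/3}$ heavy gaps and vertices. We use only good gaps that are not heavy. Designate $h=n^{1-7\eps}$ of them as \emph{exchange gaps}, and put $\ell=n^{1-12\eps}$.

For an exchange gap $i$, apply Lemma~\ref{l:base} with $B$ the set of vertices outside $\Gamma$ and $A_i$, and then apply Claim~\ref{c:smooth}. Call the resulting distribution $\mu_i$. A core at $i$ \emph{accepts} a vertex $u$ if replacing its pivot by $u$ gives an allowed core.

\begin{claim}\label{c:acc}
All but at most $4n^{1-2\eps}$ vertices $u\notin V(\Gamma)$ satisfy
\[
\sum_{i\text{ exchange gap}}\mu_i(\{P\colon P\text{ accepts }u\})\ge n^{1-11\eps}/4\,.
\]
\end{claim}

\begin{proof}
Group the sequences into classes whose members differ only in the pivot. Call a class \emph{light} if its $\mu_i$-mass is below $n^{1-\lambda-2\eps}$. The light classes have total mass at most $n^{-2\eps}$. Let $b_i(u)$ be the mass of the cores with pivot $u$ in the other classes. The pivot of $\mu_i$ is within $n^{-\xi/2}$ of the uniform distribution on $B$ in total variation, so
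\[
\sum_{u\notin V(\Gamma)}\max\{0,1/n-b_i(u)\}\le2n^{-2\eps}\,.
\]
Hence all but at most $4n^{1-2\eps}$ of these vertices satisfy $\sum_ib_i(u)\ge h/(2n)$. Moreover, at least $b_i(u)n^{\lambda-2\eps}/2$ classes that are not light contain an allowed core with pivot $u$. So $u$ is accepted with probability at least $b_i(u)n^{1-4\eps}/2$.
\end{proof}

Let $E$ be the set of vertices outside $\Gamma$ that are heavy or exceptional in Claim~\ref{c:acc}. For every good gap $i$ we also fix a smooth distribution $\mu_i'\le2n^{2\eps-\lambda}$ on allowed cores inside $V_5$. It is obtained in the same way from Lemma~\ref{l:base} with $B=V_5$.

We now run a random process that uses only the data and fresh randomness. It \emph{fails} if one of the events stated below to have probability $1-o(1)$ does not occur.

\step{Stage A.}
Form a reservoir $U\subseteq V_5$ by including each vertex independently with probability $\rho=n^{-1/4}$. By smoothness and Chernoff's inequality, with probability $1-o(1)$ we have $|U|\le2\rho n$ and $\mu_i'(U\mid Q)\ge\rho/2$ for all $i$ and $Q$.

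\step{Stage B.}
For each exchange gap $i$ draw a core from $\mu_i$ independently. Drop the cores that meet $U$, another drawn core, or the arms of an exchange gap. The remaining cores are the \emph{exchangers}, and $R$ is the set of their pivots. A drawn core contains a given vertex with probability at most $2\lambda n^{2\eps-1}$. So the expected number of dropped cores is at most $n^{1-12\eps+o(1)}$. By Claim~\ref{c:acc}, with probability $1-o(1)$ every vertex outside $V(\Gamma)\cup E$ is accepted by at least $10\ell$ exchangers.

Let $X^*$ consist of $U$ and the vertices of all drawn cores. For a fixed set $Z$ of at most $\log^7n$ vertices, the expected number of drawn cores and reservoir vertices meeting $Z$ is at most $n^{-4\eps}$. By independence, $|Z\cap X^*|\le k\lambda/\eps$ holds with probability at least $1-n^{-3k}$. We apply this to the union of each list of absorbers, and to all neighbourhoods in each possible $G$. It follows that with probability $1-o(1)$
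\begin{itemize}
\item at most half of each list of absorbers meets $X^*$,
\item and $X^*$ is thin with conditional probability at least $1-1/n$ over $G$.
\end{itemize}

\step{Stage C.}
By Proposition~\ref{p:abs} choose disjoint absorbers for all vertices of $E\cup R$ whose sets $Z$ avoid $X^*$. Next select $s$ \emph{main gaps} among the $(1-o(1))m$ good gaps that are neither heavy nor exchange gaps and whose arms avoid $X^*$. Let $X$ be the union of $V(\Gamma)$, $U$, the sets $Z$ of the chosen absorbers, the exchangers with their arms, and the arms of the main gaps. As $m\ge2n/\lambda$, we can choose $s$ so that
\[
\ell\le|V\setminus X|-\lambda s\le\ell+2\lambda\,.
\]
Since $X\subseteq V_0\cup X^*$, Proposition~\ref{p:cov} applies to the main gaps whenever $X^*$ is thin. Averaging over $G$ and applying Claim~\ref{c:smooth}, we obtain smooth distributions on allowed cores avoiding $X$, under which all loads are at most
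\[
(1+n^{-\xi/2})(1-n^{-12\eps}+n^{-1/3})\le1-n^{-1/20}\,.
\]
Choose disjoint cores for the main gaps according to Proposition~\ref{p:round}.

\step{Stage D.}
At most $2\ell$ vertices outside $X\cup E$ are still uncovered. In turn, each of them selects uniformly at random an unchanged exchanger that accepts it, and replaces its pivot. There are always at least $\ell$ choices. Let $M_1$ be the resulting set of pieces at the main gaps and at the gaps of the exchangers.

Given $U$, every set $T$ of pieces satisfies
\begin{equation}\label{e:spread}
\PP(\text{the process gets here and }T\subseteq M_1\mid U)\le n^{(\xi-\lambda)|T|}\,.
\end{equation}
To see this, multiply the conditional bounds from Stages B, C, and D. An unchanged exchanger contributes a factor of at most $2n^{2\eps-\lambda}$. A changed one contributes at most $n\cdot2n^{2\eps-\lambda}/\ell$, where the factor $n$ accounts for its original pivot. A core at a main gap contributes at most $30^\lambda\cdot2n^{2\eps-\lambda}$.

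\step{Stage E.}
Discard every piece that belongs to a conflict contained in $M_1$. By~\eqref{e:conf} and~\eqref{e:spread}, with probability $1-o(1)$ at most $n^{1/5}$ pieces are discarded. For each affected gap $i$ build a new core, drawing each vertex from $\mu_i'(\,\cdot\mid Q)$ conditioned on being an unused vertex of $U$. By Stage A and smoothness this condition always has probability at least $\rho/4$. So a given core $P$ is obtained with conditional probability at most $(4/\rho)^\lambda\mu_i'(P)$, and only if $P\subseteq U$.

\step{Stage F.}
Every vertex outside $E\cup R$ that is now uncovered lies in $U$ or in a discarded core. There are $o(\ell)$ of them. Insert them as in Stage D, using only exchangers that have been neither changed nor discarded. Again there are always at least $\ell$ choices. Let $M_2\subseteq\cK$ be the final set of pieces.

\smallskip
The process succeeds with probability $1-o(1)$. In this case $\Gamma$, the arms and cores of the pieces in $M_2$, and the sets $Z$ of the chosen absorbers are pairwise disjoint. They cover all vertices outside $E\cup R$. Insert the pieces into their gaps. For each $u\in E\cup R$ insert the path of its absorber that contains $u$ if $u$ is uncovered, and the other path if not. The result is a Hamiltonian cycle, so $M_2\in\cM$.

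Finally we estimate the probability that $M_2$ contains a given conflict $T$. Each piece of $T$ survives from $M_1$, is created in Stage E, or is created in Stage F. We fix one of these $3^{|T|}$ possibilities and multiply conditional probabilities as before.
\begin{itemize}
\item A surviving piece contributes a factor of $n^{\xi-\lambda}$, by~\eqref{e:spread}.
\item A piece from Stage F requires that $M_1$ contains one of at most $n$ pieces at its gap, and that its pivot selects this gap. It contributes $n^{\xi-\lambda}\cdot n/\ell$.
\item A piece $(i,P)$ from Stage E contributes $(4/\rho)^\lambda\mu_i'(P)$. Averaging over $U$ gives a further factor of $\rho^\lambda$, since the cores of $T$ are disjoint.
\end{itemize}
Thus each piece contributes at most $n^{2\xi-\lambda}$.

Not all pieces of $T$ survive from $M_1$, for otherwise they would have been discarded. This leaves two cases. In the first case, the pivot of some piece from Stage F lies in $U$. This gives an additional factor of $\rho$, so the probability is at most $\rho|T|(3n^{2\xi-\lambda})^{|T|}\le\rho\omega^{|T|}$.

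In the second case, some conflict $T'\subseteq M_1$ shares with $T$ the gap of a piece from Stage~E or the pivot of a piece from Stage F. This gap or vertex is not heavy. All pieces of $T'$ were discarded, so their gaps differ from those of the pieces of $T$ that survive or come from Stage~F. Hence for given $T'$, including its pieces in~\eqref{e:spread} bounds the probability by $\omega^{|T|+|T'|}$.

By~\eqref{e:conf} and~\eqref{e:deg}, the probability that $M_2$ contains any conflict is therefore at most
\[
\rho n^{1/8}+\sum_{x\text{ not heavy}}\deg(x)^2\le n^{-1/8}+(\lambda+1)n^{-3/8}=o(1)\,.
\]
So some member of $\cM$ lies in $\cK$ and contains no member of $\cG$. This contradiction proves Theorem~\ref{t:main}. \qed

\end{document}
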